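# Minimal ramification over function fields: every group for almost all $q$, nilpotent and symmetric groups for all $q$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bary-Soroker, Entin and Fehm conjectured a formula for the least number of primes ramified in a geometric $G$-extension of $\mathbb F_q(T)$. We prove it for every finite group $G$ and all but finitely many $q$, in every characteristic and with arbitrarily prescribed inertia groups. We prove it for every $q$ when $G$ is nilpotent or symmetric. We also prove Abhyankar's arithmetic conjecture for the affine line for every group and all but finitely many $q$, and for every $q$ for a class of solvable groups that includes the metabelian ones.

## 1. Introduction

Let $q$ be a power of a prime $p$, and let $G$ be a nontrivial finite group. Write $p(G)$ for the subgroup generated by the Sylow $p$-subgroups. Put
$$d_p(G)=\max\{1,\ d((G/p(G))^{\rm ab})\},$$
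where $d$ is the least number of generators. For a global function field $K$, let $r_K(G)$ be the least number of primes ramified in a Galois extension of $K$ with group $G$ that is *geometric*, meaning that it has no new constants.

The first conjecture below is the function field form of the Boston–Markin conjecture [BM].

**Conjecture A** (Bary-Soroker–Entin–Fehm [BEF, Conj. 1.4]). $r_{\mathbb F_q(T)}(G)=d_p(G)$.

**Conjecture B** (Abhyankar [Ab, §16]; [BEF, Conj. 1.9]). If $G/p(G)$ is cyclic, then $G$ is a quotient of $\pi_1(\mathbb A^1_{\mathbb F_q})$.

Call a group *$p$-by-cyclic* if it has a normal $p$-subgroup with cyclic quotient. The inertia groups of a geometric $G$-extension of $\mathbb F_q(T)$ are $p$-by-cyclic and generate $G$. This gives $r_{\mathbb F_q(T)}(G)\ge d_p(G)$. Conversely, $G$ is generated by the conjugates of $d_p(G)$ subgroups that are $p$-by-cyclic [BEF, Prop. 3.2]. The problem is to construct the extensions.

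### Previous results

- Conjecture A is proved in [BEF] for abelian groups and for many symmetric and alternating groups. Entin and Pirani [EP] prove both conjectures for $S_n$ and $A_n$ when $2<p\le n$. For $S_n$, the range $p>n$, $q\equiv3\pmod 4$, $q\le(2n-3)^2$ was known in general only under a form of Schinzel's hypothesis.
- De Witt [DW], building on [KNS], treats semiabelian $\ell$-groups with $\ell\ne p$, and $\ell$-groups with $\ell\mid q-1$. A result for all nilpotent groups is announced there, but its proof appears to be incomplete [BEF, Remark 3.5].
- For $q$ large and **prime to $|G|$**, Shusterman [Sh] and Ellenberg–Shusterman [ES] count minimally ramified extensions asymptotically. We regard that case of Conjecture A as known. Their methods use the topology of Hurwitz spaces and do not cover wild ramification.
- The geometric form of Conjecture B is Raynaud's theorem [Ra]. Over a given finite field, Conjecture B was known for particular families of groups; see [HOPS, §5] and [EP].

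### New results

For large $q$, the two necessary conditions on inertia groups stated above are sufficient.

**Theorem 1.** *Fix a finite group $G$ and an integer $r\geq1$. The following holds for all but finitely many prime powers $q$. Let $I_1,\dots,I_r$ be nontrivial $p$-by-cyclic subgroups whose conjugates generate $G$. Then there is a geometric $G$-extension of $\mathbb F_q(T)$ ramified at exactly $r$ primes, with inertia groups $I_1,\dots,I_r$.*

*In particular, for every finite group, Conjecture A holds for all but finitely many $q$.*

The next two theorems have no exceptional fields.

**Theorem 2.** *Let $K$ be any global function field of characteristic $p$. If $G$ has a normal $p$-subgroup with nilpotent quotient, then $r_K(G)\le d_p(G)$. In particular, Conjecture A holds for all nilpotent groups and all $q$.*

**Theorem 3.** *Conjecture A holds for $S_n$ for all $n\ge2$ and all $q$.*

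**Theorem 4.** *Suppose that $G/p(G)$ is cyclic. There is a surjection $\pi_1(\mathbb A^1_{\mathbb F_q})\to G$ mapping the geometric fundamental group onto $p(G)$ in each of these cases:*

*(a) $q$ is sufficiently large in terms of $G$;*

*(b) $q$ is arbitrary, and $p(G)$ is solvable with abelian Sylow $\ell$-subgroups for all $\ell\ne p$.*

Case (b) applies whenever $p(G)$ is metabelian.

We do not prove either conjecture for all pairs $(G,q)$, and our bounds on $q$ are not explicit. The full Conjecture A contains the regular inverse Galois problem over every finite field.

### Methods

Ordinary patching [Ha] adds branch points each time it enlarges the group. For Theorem 1 we instead patch the Galois conjugates of a single cover, as in work on constant embedding problems [Pop]. This can enlarge the group without adding a *closed* branch point. A subnormality criterion of Wielandt shows that repeating the operation reaches $G$.

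For Theorem 2 we follow the Scholz–Reichardt induction. We kill each obstruction by substitutions $T\mapsto T^{\ell}$ under which the ramified primes stay prime, so no auxiliary primes are needed. Such substitutions were used to produce irreducible polynomials in [Pol] and [BEF].

Theorem 4(a) adapts Raynaud's gluing argument, and we claim no novelty for that method. Harbater and Stevenson [HS] prove closely related results over non-closed fields. Theorem 4(b) makes the split case of Serre's argument [Se] arithmetic, by applying Chebotarev's theorem to a Fourier transform.

## 2. Preliminaries

A *$G$-cover* over a field $k$ is a smooth projective $k$-curve $Y$, possibly disconnected, with a $G$-action and a finite invariant map $Y\to\mathbb P^1_k$ that is generically a $G$-torsor. Its *inertia groups* are the stabilizers of geometric points.

If $k$ is perfect and $U\subset\mathbb P^1_k$ is a dense open set, a homomorphism $\rho:\pi_1(U)\to G$ defines a $G$-cover. Write $\bar U=U_{\bar k}$, and call $\rho(\pi_1(\bar U))$ the *geometric image*. The cover is geometrically connected exactly when the geometric image is $G$.

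From now on $k$ is perfect of characteristic $p\ge0$, with absolute Galois group $\widehat{\mathbb Z}$ generated by $\sigma$. We write $k_m$ for its extension of degree $m$. In characteristic $0$, "$p$-by-cyclic" means cyclic.

Let $S$ be a nonempty finite set of closed points of $\mathbb P^1_k$, and put $U=\mathbb P^1_k\setminus S$. Let $A$ be a finite $\pi_1(U)$-module of order invertible in $k$. The Hochschild–Serre spectral sequence gives
$$H^1(U,A)\twoheadrightarrow H^1(\bar U,A)^\sigma,\qquad H^2(U,A)=H^1(k,H^1(\bar U,A)).\tag{1}$$
For any finite module $A$, the group $H^2(\pi_1(U),A)$ injects into $H^2(U,A)$.

For $n$ invertible in $k$, let $D_n(S)$ be the Galois module of functions $S(\bar k)\to\operatorname{Hom}(\mu_n,\mathbb Z/n)$. Let $D_n^0(S)$ be the submodule of functions with sum zero. By Kummer theory, restriction to inertia groups gives
$$H^1(\bar U,\mathbb Z/n)=D_n^0(S).\tag{2}$$
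For a map $\mathbb P^1\to\mathbb P^1$ unramified above $S$, pullback of classes corresponds to pullback of functions.

**Lemma 5.** *Let $v$ be a closed point whose degree is divisible by $n[k(\mu_n):k]$. Then some $\mathbb Z/n$-cover is totally ramified at $v$ and unramified elsewhere.*

*Proof.* Let $\alpha$ be a geometric point of $v$, and let $\varepsilon$ generate $\operatorname{Hom}(\mu_n,\mathbb Z/n)$. The function $\sigma^i\alpha\mapsto\sigma^i\varepsilon$ is well defined and invariant. It takes each of its values a multiple of $n$ times, so its sum is zero. Apply (1) and (2). ∎

The next lemma is a form of a standard fact about $p$-embedding problems.

**Lemma 6.** *Suppose $p>0$. Let $P$ be a normal $p$-subgroup of $G$, and let $\bar\rho:\pi_1(U)\to G/P$ be surjective. Then $\bar\rho$ has a lift $\rho$ to $G$ whose geometric image contains $P$. If $\bar\rho$ is totally ramified at $v\in S$, we can choose $\rho$ totally ramified at $v$.*

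*Proof.* By induction we may assume that $P=V$ is a minimal normal subgroup, hence a simple $\mathbb F_p[G/V]$-module. Let $X\to U$ be the connected torsor defined by $\bar\rho$. Consider the exact sequence of étale sheaves
$$0\to V\to V\otimes\mathcal O\xrightarrow{\,1\otimes{\rm Frob}-1\,}V\otimes\mathcal O\to0 .$$
Since $U$ is affine, it gives $H^2(U,V)=0$. Hence a lift $\rho_0$ exists, and $c\rho_0$ is another lift for every cocycle $c$ with values in $V$.

Fix $v\in S$ and a function $t\in\mathcal O(U)$ with a pole at $v$. Let $\bar k((z))$ be the completed function field of $X_{\bar k}$ at a point above $v$, and let $e>0$ be the pole order of $t$ there. Take a nonzero section $m$ of the vector bundle $V\otimes\mathcal O$. After multiplying $m$ by $t$ if necessary, one of its coordinates $f\in\mathcal O(X)$ is nonconstant. Write $f=f_0^{p^a}$ in $\bar k((z))$, with $df_0\ne0$.

For large $b$, the equation $y^p-y=f_0t^{p^b}$ has no solution in $\bar k((z))$. Indeed, $y$ would have pole order $ep^{b-1}+O(1)$, whereas $dy=-t^{p^b}df_0$ has pole order $ep^b+O(1)$.

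So the cocycle $c$ attached to $t^{p^{a+b}}m$ is nontrivial on an inertia subgroup of $\pi_1(X)$ above $v$. Therefore one of $\rho_0$ and $c\rho_0$ has an inertia group at $v$ that meets $V$ nontrivially. Call this lift $\rho$.

Its geometric image meets $V$ in a nonzero submodule, so it contains $V$. If $\bar\rho$ is totally ramified at $v$, the same argument applies to the inertia group. ∎

## 3. Nilpotent groups: proof of Theorem 2

In this section $k=\mathbb F_q$.

**Proposition 7.** *Let $N$ be nilpotent of order $n$ prime to $p$, with $N^{\rm ab}$ generated by $d\geq1$ elements. Put $M=n^3$. Let $F_1,\dots,F_d\in k[T]$ be distinct monic irreducible polynomials, different from $T$. Suppose that each $F_i(T^M)$ is irreducible and that each field $k[T]/(F_i)$ contains $\mu_n$. Then there is a geometrically connected $N$-cover unramified outside the $d$ primes $F_i(T^M)$.*

For example, one may take primitive polynomials $F_i$ with $M\mid q^{\deg F_i}-1$.

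*Proof.* For $j\mid M$, let $S_j$ consist of the $d$ closed points $F_i(T^j)=0$, and put $U_j=\mathbb P^1\setminus S_j$. For $jj'\mid M$, the map $T\mapsto T^{j'}$ from $U_{jj'}$ to $U_j$ is totally ramified above $0\in U_j$. It therefore factors through no nontrivial connected étale cover of $\bar U_j$. Thus pullback along it preserves geometric images.

*Claim. If $\ell$ is prime and $j\ell^2\mid M$, then the pullback*
$$H^2(U_j,\mathbb Z/\ell)\to H^2(U_{j\ell^2},\mathbb Z/\ell)$$
*is zero.*

By (1) and (2), this map is obtained by applying $H^1(k,-)$ to the composite
$$D^0_\ell(S_j)\subset D_\ell(S_j)\longrightarrow D_\ell(S_{j\ell})\longrightarrow D^0_\ell(S_{j\ell^2}).$$
The last arrow lands in the functions of sum zero because each fibre has $\ell$ points.

Each $v\in S_j$ has a single point $v'\in S_{j\ell}$ above it. We have $[k(v'):k(v)]=\ell$ and $\mu_\ell\subset k(v)$. By Shapiro's lemma, the middle map induces the sum of the restriction maps
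$$H^1(k(v),\mathbb Z/\ell)\to H^1(k(v'),\mathbb Z/\ell).$$
These vanish, because $k(v')$ is the only extension of $k(v)$ of degree $\ell$. This proves the claim.

Lemma 5 applies to each point of $S_n$. The product of the resulting covers gives a geometrically surjective map $\pi_1(U_n)\to(\mathbb Z/n)^d$, and hence one onto $N^{\rm ab}$.

Now pass from $N^{\rm ab}$ to $N$ through central extensions with kernels of prime order. At a step with kernel $\mathbb Z/\ell$, the obstruction to lifting lies in $H^2(U_j,\mathbb Z/\ell)$. By the claim, a lift exists on $U_{j\ell^2}$. The kernel lies in the commutator subgroup of a nilpotent group, hence in its Frattini subgroup. So the lift is again geometrically surjective.

We reach $N$ at level $n\,|[N,N]|^2$, which divides $M$. Finally, pull back to $U_M$. ∎

*Proof of Theorem 2.* The Sylow $p$-subgroup $P$ of $G$ is normal, and $N=G/P$ is nilpotent. Put $d=d_p(G)$ and $M=|N|^3$. Let $k$ be the constant field of $K$, and put $f=[k(\mu_M):k]$.

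Choose a large prime number $\delta$ not dividing $f|G|$. By Weil's bound, $K$ has a place $Q$ of degree $\delta$. By Riemann–Roch, some $h\in K$ has polar divisor $Q$. Put $u=h^M$. Then $K/k(u)$ is separable of degree $\delta M$, and its completion at $u=\infty$ is the field $k_\delta((1/h))$.

Consider the automorphism of $k_{\delta f}((1/h))$ that acts as $\sigma^f$ on constants and multiplies $h$ by a primitive $M$-th root of unity. It fixes $\mu_M$. Since $\delta\nmid fM$, it permutes the $\delta M$ embeddings of $K$ over $k(u)$ in a single cycle.

Apply Chebotarev's theorem to the Galois closure of $K/k(u)$, which contains $\mu_M$. It shows that infinitely many primes of $k(u)$ are inert in $K$ and have residue field containing $\mu_M$. Choose $d$ such primes $F_1(u),\dots,F_d(u)$, different from $0$ and $\infty$.

Proposition 7 and Lemma 6 give a geometric $G$-extension $L/k(h)$ unramified outside the primes $F_i(h^M)$. Each of these primes is inert in $K$. Since $[K:k(h)]=\delta$ is prime to $|G|$, the extension $LK/K$ is geometric with group $G$. It is ramified at no more than $d$ primes. ∎

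## 4. All finite groups: proof of Theorem 1

### 4.1. Pseudo-finite fields

A field $k$ as in §2 is *pseudo-finite* if every geometrically integral $k$-variety has a rational point. Finite extensions of pseudo-finite fields are pseudo-finite. So are nonprincipal ultraproducts of distinct finite fields. See [Ax] and [FJ].

We use two ways of specializing.

**(S1)** If $k$ is pseudo-finite, every finitely generated $k$-subalgebra of $k((s))$ has a $k$-homomorphism to $k$. Indeed, such an algebra is geometrically integral.

**(S2)** Let $k$ be an ultraproduct of fields $\mathbb F_q$, and let $R\subset k$ be a finitely generated subring. Since $R$ is finitely presented, the inclusion is induced by homomorphisms $R\to\mathbb F_q$, defined for almost all $q$ in the sense of the ultrafilter. By Łoś's theorem, a monic polynomial over $R$ that is irreducible over $k$ stays irreducible for almost all $q$.

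Both are applied after spreading out. Suppose that a geometrically connected $G$-cover over some field has branch locus defined by a separable product $F_1\cdots F_r$ of monic polynomials. Let $I_j$ be an inertia group above a root of $F_j$. Then the cover has a smooth projective model over a finitely generated subring $R$ such that every fibre has the following properties:

- it is a geometrically connected $G$-cover;
- it is étale outside $F_1\cdots F_r=0$, and this polynomial is separable;
- it has $I_j$ as an inertia group above a root of $F_j$.

The first two are standard [EGA IV, §§8, 9, 17]. For the third, localize $R$ so that a point $y$ with stabilizer $I_j$ extends over a finite extension of $R$. Then remove from $\operatorname{Spec}R$ the images of the proper closed sets $\{\gamma y=y\}$ for $\gamma\notin I_j$.

### 4.2. Gluing

Put $\mathbb K=k((s))$, and let $x$ be the coordinate on $\mathbb P^1_{\mathbb K}$. For $a\in\bar k$ with minimal polynomial $f_a$ over $k$, define affinoids
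$$D_a=\{|f_a(x)|\le|s|\},\qquad C_a=\{|f_a(x)|=|s|\}.$$
Since $f_a$ is separable, $D_a$ is isomorphic to the disc $|x-a|\le|s|$ over $k(a)((s))$. Geometrically it is a disjoint union of discs, one around each conjugate of $a$.

On $D_a$ we use the coordinate $t=(x-a)/s^2$. Then $D_a$ is $\{|t|\le|s|^{-1}\}$ and $C_a$ is $\{|t|=|s|^{-1}\}$. A cover $Z$ of the $t$-line over $k(a)$ thus restricts to a cover of $D_a$. The finite branch points of $Z$ lie in $D_a\setminus C_a$.

Given pairwise nonconjugate elements $a_i$, let $W$ be the complement of the sets $D_{a_i}\setminus C_{a_i}$. It is a geometrically connected affinoid containing $\infty$. We need three facts.

**(G1)** Finite covers with $G$-action of $W$ and of the $D_{a_i}$, identified equivariantly over the $C_{a_i}$, glue to a finite algebraic cover of $\mathbb P^1_{\mathbb K}$ with $G$-action. This is gluing of coherent algebras followed by rigid GAGA [FP, Ch. 4], [Ha, §4].

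**(G2)** The restriction of $Z$ to $C_a$ is obtained from its restriction to $k(a)((1/t))$ by base change. Indeed, $1/t$ is a topologically nilpotent unit on $C_a$, so there is a ring map $k(a)((1/t))\to\mathcal O(C_a)$.

**(G3)** If $Z$ is geometrically connected, then $Z|_{D_a}$ is geometrically connected over $k(a)((s))$.

To prove (G3), let $\mathbf C$ be a completed algebraic closure of $\mathbb K$. Let $B$ be the coordinate ring of $Z$ above the affine line. It is a finite free $k(a)[t]$-module. Every nonzero element of $B\otimes_{k(a)[t]}\mathbf C\langle t\rangle$ can be scaled to have nonzero reduction in the domain $B\otimes_{k(a)}\bar k$. So this ring is a domain, and the cover is connected above $|t|\le1$. Each component above the larger disc is finite flat over it, and therefore meets this connected part. This proves (G3).

### 4.3. Enlarging the group without adding closed branch points

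**Proposition 8.** *Let $k$ be pseudo-finite, and let $g\in G$ have order $m$. Let $H_1,\dots,H_n$ be subgroups such that the groups $g^jH_ig^{-j}$ together generate $G$. For each $i$, let $Z_i$ be a geometrically connected $H_i$-cover over $k_m$.*

*Then there is a geometrically connected $G$-cover over $k$ whose closed branch points correspond bijectively to the disjoint union of the sets of closed branch points of the $Z_i$. Corresponding points have the same inertia groups, up to conjugacy in $G$.*

*Proof.* Since $k_m$ is pseudo-finite, $Z_i$ has an unramified $k_m$-point. Choose the coordinate $t$ so that this point lies above $t=\infty$. Choose pairwise nonconjugate generators $a_1,\dots,a_n$ of $k_m$ over $k$. By Hensel's lemma and (G2), the chosen point gives a section of $Z_i$ over $C_{a_i}$.

Let $E$ be the $G$-torsor over $k$ with a geometric point $e$ satisfying $\sigma e=ge$. Then $e\in E(k_m)$, so $e$ gives a section of the constant torsor $W\times E$ over each $C_{a_i}$.

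Glue $W\times E$ to the induced covers $(G\times^{H_i}Z_i)|_{D_{a_i}}$ by matching these sections. By (G1) we obtain a $G$-cover $Y$ over $\mathbb K$. It is smooth because each piece is.

We show that $Y$ is geometrically connected. Let $G_0$ be the stabilizer of the geometric component through $y=(\infty,e)$. This component contains the sheet $W\times\{e\}$. By (G3), it also contains the copy of $Z_i$ above the disc centred at $a_i$. That copy is $H_i$-stable, so $H_i\subset G_0$.

Extend $\sigma$ to an automorphism of $\overline{\mathbb K}$ over $\mathbb K$. It commutes with $G$ and sends $y$ to $gy$. Hence the stabilizer of the component through $gy$ equals both $G_0$ and $gG_0g^{-1}$. So $G_0$ contains every $g^jH_ig^{-j}$, and $G_0=G$. As $G$ permutes the components transitively, $Y$ is geometrically connected.

A closed branch point of $Z_i$ of degree $f$ over $k_m$, represented by $\beta\in\bar k$, contributes the branch points
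$$\sigma^j(a_i)+s^2\sigma^j(\beta),\qquad 0\le j<mf.$$
All the points listed in this way are distinct, and $Y$ has no other branch points.

Spread out and apply (S1), including $s$ in the algebra. Let $s_0\in k$ be the image of $s$. The listed points stay distinct, and each list becomes the Galois orbit of $a_i+s_0^2\beta$. It is therefore one closed point. Geometric connectedness and inertia groups are preserved. ∎

The group theory we need is due to Wielandt.

**Lemma 9.** *Let $H$ be a proper subgroup of $G$ whose conjugates generate $G$. Then some $g\in G\setminus H$ satisfies $g\in\langle H,gHg^{-1}\rangle$.*

*Proof.* The subgroup $H$ is not subnormal in $G$. Let $L$ be minimal among the subgroups that contain $H$ and in which $H$ is not subnormal. Wielandt's zipper lemma [Is, Thm. 2.9] says that in this situation $H$ lies in a unique maximal subgroup $M$ of $L$.

Since $H$ is subnormal in $M$, the group $M$ is not normal in $L$. So $M$ is its own normalizer in $L$. Take $g\in L\setminus M$.

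If $\langle H,gHg^{-1}\rangle\ne L$, then $gHg^{-1}\subset M$. This gives $H\subset g^{-1}Mg\neq M$, contrary to uniqueness. Thus $\langle H,gHg^{-1}\rangle=L$, and this group contains $g$. ∎

### 4.4. End of the proof

Fix $p\ge0$ and nontrivial $p$-by-cyclic subgroups $I_1,\dots,I_r$ whose conjugates generate $G$. Call a subgroup $H$ containing them *good* if the following holds over every pseudo-finite field of characteristic $p$: there is a geometrically connected $H$-cover with exactly $r$ closed branch points and inertia groups $I_1,\dots,I_r$.

Over any such field, Lemmas 5 and 6 give an $I_j$-cover that is totally ramified at one closed point and unramified elsewhere. Total ramification makes it geometrically connected. Proposition 8 with $g=1$ now shows that $\langle I_1,\dots,I_r\rangle$ is good.

Let $H$ be a maximal good subgroup, and suppose $H\ne G$. Take $g$ as in Lemma 9, let $m$ be its order, and put $L=\langle H,gHg^{-1}\rangle$. Then $g\in L$ and $L\neq H$. Given $k$, goodness supplies an $H$-cover over $k_m$. Apply Proposition 8 to this one cover, inside the group $L$. It shows that $L$ is good, a contradiction. Hence $G$ is good.

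Now suppose that Theorem 1 fails for infinitely many $q$. We may assume that it fails for the same subgroups $I_1,\dots,I_r$. Let $k$ be a nonprincipal ultraproduct of these fields.

If $k$ has characteristic $p>0$, so do almost all the fields, and the $I_j$ are $p$-by-cyclic. If $k$ has characteristic $0$, almost all the fields have characteristic greater than $|G|$, and the $I_j$ are cyclic. In both cases the required cover exists over $k$.

Move its branch points away from $\infty$, spread out, and apply (S2) to the $r$ irreducible polynomials defining them. This gives the required cover over almost all of the chosen fields, a contradiction.

The assertion about Conjecture A follows by taking the $d_p(G)\le|G|$ subgroups provided by [BEF, Prop. 3.2]. ∎

## 5. Symmetric groups: proof of Theorem 3

The case $n=2$ follows from Theorem 2. The case $p\le n$ is covered by [BEF, Thm. 1.6] and [EP, Thm. 2]. So assume $p>n\ge3$.

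**Step 1: a three-point cover.** We construct a map $f:\mathbb P^1\to\mathbb P^1$ over $\mathbb F_p$, of degree $n$ and with geometric monodromy $S_n$. It will be branched only above $0,1,\infty$, with inertia generated by:

- an element of order $2$ above $0$;
- an element of order dividing $2\ell$ above $\infty$, where $\ell\in\{3,5\}$ and $\ell\le n$;
- an odd permutation above $1$.

For $n=4,6$, the map $x^{n-1}(x-1)$ has three rational branch points. Their inertia generators are a transposition, an $(n-1)$-cycle and an $n$-cycle. Move these points to $0,\infty,1$.

Otherwise put $j=1$ if $n$ is odd, and $j=2$ if $n\ge8$ is even. Put $m=n-j$, which is even, and $\ell=2j+1$. Define
$$g(y)=\begin{cases}1-my,&j=1,\\ 1-my+\tfrac{m^2-1}{3}y^2,&j=2,\end{cases}\qquad \psi(y)=(1+y)^mg(y).$$
The coefficients of $\psi$ in odd degrees below $\ell$ vanish. So $\psi(y)=A(y^2)+y^\ell B(y^2)$ for polynomials $A$ and $B$. With $x=y^2$,
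$$A(x)^2-x^\ell B(x)^2=(1-x)^m\,g(y)g(-y).$$

The polynomials $\psi(y)$ and $\psi(-y)$ have degree $n$. They are coprime, because $g(1)\ne0$, $g(0)=1$ and $g(y)-g(-y)=-2my$. Hence $f=A^2/(x^\ell B^2)$ has degree $n$. Its numerator and denominator have degrees of opposite parity, so $f(\infty)\in\{0,\infty\}$.

We have $\deg A+\deg B\le n-j-1$. Therefore $f^{-1}\{0,1,\infty\}$ has at most $n+2$ points: the roots of $AB$, the points $0,1,\infty$, and the $j$ roots of $g(y)g(-y)$ as a polynomial in $x$.

The Riemann–Hurwitz formula forces equality and excludes further branching. So the inertia generators are a product of disjoint transpositions above $0$, an $\ell$-cycle times disjoint transpositions above $\infty$, and an $m$-cycle above $1$.

The monodromy group thus contains an $\ell$-cycle and an $m$-cycle. If $j=1$, it is doubly transitive. If $j=2$, the $m$-cycle forces any nontrivial blocks to be pairs, and a $5$-cycle preserves no partition into pairs. So the group is primitive in both cases.

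By Jordan's theorems, a primitive group contains $A_n$ if it contains a $3$-cycle, or a $5$-cycle with $n\ge8$. The $m$-cycle is odd, so the group is $S_n$.

**Step 2: removing two branch points.** Choose $\epsilon=\pm1$ with $\ell\mid q^2-\epsilon$. Let $w\in\overline{\mathbb F}_q^\times$ have order $q^2-\epsilon$. Then $\alpha=w+w^{-1}$ lies in $\mathbb F_{q^2}\setminus\mathbb F_q$.

Let $D$ be the polynomial with $D(z+z^{-1})=z^\ell+z^{-\ell}$. If $z^\ell=w$, then $z$ has order $\ell(q^2-\epsilon)$. The congruence $q^{2i}\equiv\pm1$ modulo this order forces $\ell\mid i$. Hence $D-\alpha$ is irreducible over $\mathbb F_{q^2}$.

It follows that
$$F=(D-\alpha)(D-\alpha^q)$$
is irreducible over $\mathbb F_q$. Completing the square, write $F=u^2-c$ with $u\in\mathbb F_q[T]$ of degree $\ell$ and $c\in\mathbb F_q^\times$.

Pull back the Galois closure of $f$ along $h=u^2/c$. The ramification indices of $h$ above $0$ are even, and its index above $\infty$ is $2\ell$. By Abhyankar's lemma, the pullback is ramified only above $h=1$, which is the prime $F$.

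Let $M\le S_n$ be the geometric image of the pullback. Geometrically, $h$ factors through the subcover attached to $M$. Since $h$ is unramified above $1$, so is that subcover. Hence $M$ contains all conjugates of an odd permutation, and $M=S_n$. ∎

## 6. The affine line: proof of Theorem 4

Put $N=p(G)$. If $N=1$, use a constant field extension. So assume $p\mid|G|$.

### 6.1. Large fields

Only finitely many $p$ divide $|G|$, so we may fix $p$. Let $k$ be pseudo-finite of characteristic $p$, and let $P$ be a Sylow $p$-subgroup of $G$. By the Frattini argument, some $g$ normalizing $P$ generates $G/N$. Replacing $g$ by a power, we may assume that its order $n$ is prime to $p$.

Raynaud's theorem [Ra] says that a group generated by its $p$-subgroups is the group of a connected étale cover of $\mathbb A^1_{\bar k}$. Let $Z$ be such a cover for $N$. After a substitution $t\mapsto t^e$ with $p\nmid e$, its inertia groups are $p$-groups. It stays connected, because $N$ has no nontrivial quotient of order prime to $p$.

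Choose a point above $\infty$ whose inertia group lies in $P$. Choose a multiple $m$ of $n$ such that $Z$, its $N$-action and this point are defined over $k_m=k(a)$. Over $k_m((1/t))$, the cover is then induced from a $P$-torsor. By (G2), the same holds over $B=\mathcal O(C_a)$. Call the resulting $P$-torsor $\mathcal T$.

Regard $E=\operatorname{Spec}k_n$ as a $\langle g\rangle$-torsor, and let $\mathcal P$ be the twist of $P$ by $E$. A $\mathcal P$-torsor is the same as a $P\rtimes\langle g\rangle$-torsor whose quotient by $P$ is identified with $E$. Put $A=\mathbb K[x,1/f_a]$, which is a dense subring of $B$.

*Claim. The map $H^1(A,\mathcal P)\to H^1(B,\mathcal P)$ is surjective.*

First let $\mathcal V$ be a twist by $E$ of an elementary abelian $p$-group. After tensoring with $k_n$, Artin–Schreier theory gives $H^2(A,\mathcal V)=0$. It also gives surjectivity of $H^1(A,\mathcal V)\to H^1(B,\mathcal V)$, because $A$ is dense and every topologically nilpotent element has the form $y^p-y$. Both statements descend from $k_n$, since $p\nmid n$.

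Now let $\mathcal V$ be the $p$-torsion of the centre of $\mathcal P$, and let $\xi\in H^1(B,\mathcal P)$. By induction, its image modulo $\mathcal V$ comes from a class over $A$. That class lifts to some $\eta\in H^1(A,\mathcal P)$, since $H^2(A,\mathcal V)=0$. Over $B$, the classes $\xi$ and $\eta$ differ by an element of $H^1(B,\mathcal V)$. This element also comes from $A$, which proves the claim.

The torsor $E$ is trivial over $B$. So the claim gives a $P\rtimes\langle g\rangle$-torsor over $A$, with quotient $E$, whose restriction to $B$ is induced from $\mathcal T$. Induce it to $G$ and extend it across $x=\infty$ by normalization. By (G1), we can glue its restriction to $W$ with $(G\times^NZ)|_{D_a}$. Above the affine line we obtain a $G$-torsor $Y\to\mathbb A^1_{\mathbb K}$.

The torsor $Y/N$ has degree $c=[G:N]$ prime to $p$, so it is constant. Evaluating at a rational point of $W$ shows that it is the affine line over $k_c((s))$. By (G3), $N$ stabilizes a geometric component of $Y$. Therefore $Y$ is geometrically connected over $k_c((s))$.

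Write $k_c=k[X]/(\phi)$. Spread out the torsor together with its map to $\operatorname{Spec}\mathbb K[X]/(\phi)$, keeping the fibres of that map geometrically connected. Any specialization in which $\phi$ stays irreducible and separable is then a connected $G$-torsor. Its geometric image has index $c$ and is generated by $p$-subgroups, so it equals $N$.

By (S1), such a torsor exists over $k$. The ultraproduct argument of §4.4, with (S2) applied to $\phi$, now proves (a). ∎

### 6.2. Arbitrary finite fields

Let $k=\mathbb F_q$. We prove (b) by induction on $|G|$. By Lemma 6, we may assume that $G$ has no nontrivial normal $p$-subgroup.

**Reduction to a split extension.** The Fitting subgroup $F$ of $N$ is abelian of order prime to $p$, so $F\ne N$. Choose a minimal normal subgroup $M/F$ of $G/F$ inside $N/F$. It is an $\ell$-group for some prime $\ell$, possibly $p$. Let $R$ be a Sylow $\ell$-subgroup of $M$, and let $F_0$ be the prime-to-$\ell$ part of $F$.

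The group $A=[F_0,R]=[F_0,M]$ is normal in $G$. It is nontrivial because $M$ is not nilpotent. Coprime action gives $F_0=A\times C_{F_0}(R)$ and $[A,R]=A$. The Frattini argument then gives
$$G=A\rtimes H,\qquad H=N_G(R),\qquad [A,p(H)]=A.$$

By induction there is a surjection $\rho:\pi_1(\mathbb A^1_k)\to H$ with geometric image $p(H)$. It makes $A$ a lisse sheaf. After a substitution $T\mapsto T^e$ with $e$ large and prime to $p$, all positive upper ramification jumps of $\rho$ at $\infty$ exceed $1$.

**A family of cohomology groups.** For $b\in\bar k^\times$, put $\lambda_b(z)=z^p-bz$. These are pairwise nonisomorphic cyclic covers of $\mathbb A^1_{\bar k}$, each with Swan conductor $1$. With $\Lambda=\mathbb Z/|A|$, write $\lambda_{b*}\Lambda=\Lambda\oplus\mathcal W_b$, and put
$$M_b(A)=H^1(\mathbb A^1_{\bar k},A\otimes\mathcal W_b).$$

Let $A_1,\dots,A_t$ be the maximal $H$-submodules of $A$. Each map $M_b(A)\to M_b(A/A_i)$ is onto, because $H^2$ vanishes on $\mathbb A^1_{\bar k}$.

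Moreover $M_b(A/A_i)\neq0$. Indeed, $A/A_i$ is geometrically nontrivial, so it is wildly ramified at $\infty$. Hence all slopes of $(A/A_i)\otimes\mathcal W_b$ are at least $1$, and some exceed $1$. Its Swan conductor therefore exceeds its rank, and the Euler–Poincaré formula applies [Ka, Chs. 1–2].

The $\mathcal W_b$ are the fibres of a lisse sheaf on $\mathbb G_m\times\mathbb A^1$ over $k$. By generic base change [De, Thm. 1.9], the groups $M_b(A)$ are the stalks of a finite lisse sheaf on a dense open subset of $\mathbb G_{m,k}$. By Chebotarev's theorem, $\operatorname{Gal}(\bar k/k(b))$ acts trivially on $M_b(A)$ for infinitely many $b$.

Choose pairwise nonconjugate such elements $b_1,\dots,b_t$. Choose $x_i\in M_{b_i}(A)$ with nonzero image in $M_{b_i}(A/A_i)$.

**Descent to $k$.** Let $b$ range over all conjugates of the $b_i$. Choose $\mathbb F_Q\supset k$ containing these elements and the kernels of the $\lambda_b$. Put $h(T)=T^Q-T$. This Lang isogeny factors as $h=\lambda_b\circ\nu_b$ for a unique additive polynomial $\nu_b$. Uniqueness gives $\sigma\nu_b=\nu_{\sigma b}$.

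The kernels of the $\nu_b$ are distinct subgroups of index $p$ in the deck group $\mathbb F_Q$ of $h$. Since $p\nmid|A|$, decomposition under that group gives an inclusion
$$H^1(\mathbb A^1_{\bar k},A)\ \oplus\ \bigoplus_bM_b(A)\ \subset\ H^1(\mathbb A^1_{\bar k},h^*A).\tag{3}$$
It is Galois equivariant and functorial in $A$.

Each $x_i$ has exactly one conjugate in each summand indexed by a conjugate of $b_i$. Let $x$ be the sum of all these classes. It is Galois invariant. By (1), it comes from a homomorphism $\rho':\pi_1(\mathbb A^1_k)\to A\rtimes H$ lifting $\rho\circ h_*$.

Every degree $p$ subcover of $h$ has Swan conductor $1$. So $h$ is geometrically disjoint from the cover defined by $\rho$. Hence $\rho\circ h_*$ is still surjective, with geometric image $p(H)$.

The geometric image of $\rho'$ meets $A$ in an $H$-submodule. Suppose that this submodule lies in $A_i$. Then $x$ modulo $A_i$ is inflated from $p(H)$, so it lies in the first summand of (3) for $A/A_i$. This contradicts the choice of $x_i$.

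Thus the geometric image contains $A$. It equals $A\,p(H)=N$, and $\rho'$ is surjective. ∎
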